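\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\bt}{\boldsymbol t}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Bethe Vectors in the Hubbard Model]
{Norms and Completeness of Bethe Vectors\\ in the Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

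\begin{abstract}
We prove that the Bethe ansatz for the one-dimensional Hubbard model is complete for every length of the chain and every non-zero real coupling. The Lieb--Wu equations are taken in a polynomial form that accounts for singular solutions. All solutions are non-degenerate and self-conjugate, and their Bethe vectors form an orthogonal basis of the space of highest weight states. No string hypothesis is used.

The proof rests on the formula, conjectured by G\"ohmann and Korepin and proved here, that expresses the norm of a Bethe vector through the Hessian of the master function. The results hold for periodic and twisted boundary conditions. For complex parameters completeness holds with multiplicities.
\end{abstract}

\maketitle

\section{Introduction}

Three questions accompany any solution of a model by the Bethe ansatz: whether the Bethe vectors are non-zero, what their norms are, and whether they span the space of states. For the $sl_{r+1}$ Gaudin model Mukhin and Varchenko \cite{MV} identified the norm with the Hessian of the master function. They also proved generic completeness for products of first and last fundamental modules. The norm formula was extended to all simple Lie algebras in \cite{V}. Completeness, with the Bethe equations suitably rewritten, is now known for Gaudin models \cite{MTV2, R} and for rational spin chains of type $A$ \cite{MTV1, T, CLV}.

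We answer the three questions for the Hubbard chain, which is not covered by those results. Its hamiltonian
\begin{equation}\label{H}
H=-\sum_{x=1}^L\sum_{s=1}^2\bigl(c^\dagger_{x,s}c_{x+1,s}+c^\dagger_{x+1,s}c_{x,s}\bigr)+U\sum_{x=1}^L n_{x,1}n_{x,2}
\end{equation}
acts on a fermionic Fock space of dimension $4^L$. In 1968 Lieb and Wu \cite{LW} constructed eigenfunctions with $N$ electrons, $M$ of them with spin down, from solutions of the equations
\[
e^{ik_jL}=\prod_{a=1}^M\frac{\lambda_a-\sin k_j-iU/4}{\lambda_a-\sin k_j+iU/4},\qquad
\prod_{j=1}^N\frac{\lambda_a-\sin k_j-iU/4}{\lambda_a-\sin k_j+iU/4}
=\prod_{b\ne a}\frac{\lambda_a-\lambda_b-iU/2}{\lambda_a-\lambda_b+iU/2}.
\]
For even $L$ the model has an $so_4$ symmetry \cite{YZ}. Essler, Korepin and Schoutens showed that regular Bethe vectors are highest weight vectors \cite{EKS1}. They argued that these vectors and their descendants give all $4^L$ states \cite{EKS2}, but their count assumes the string hypothesis, which is not exact on a finite chain. Goldbaum \cite{Go} gave a rigorous treatment of the real solution that describes the ground state. G\"ohmann and Korepin \cite{GK} conjectured that the norm of a Bethe vector is an explicit multiple of the Hessian of a function generating the Lieb--Wu equations. See \cite{EFGKK} for an account of the subject. We know of no earlier proof of completeness or of the norm formula.

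\bigskip

We prove the norm formula in Theorem \ref{norm thm} and completeness in Theorems \ref{complex thm} and \ref{real thm}. As in the Heisenberg chain, some eigenvectors correspond to points where the equations contain a factor $0/0$. We therefore write the equations in a polynomial form, which is equivalent to the usual one away from such points and from repeated roots.

For the periodic chain of even length the result is the following. {\it Let $U\neq0$ be real and let $0\le 2M\le N\le L$. Then the polynomial Lieb--Wu equations have exactly
\[
\frac{(N-2M+1)(L-N+1)}{(L+1)(L+2)}\binom{L+2}{M}\binom{L+2}{N-M+1}
\]
solutions. Each is non-degenerate and is invariant under complex conjugation of the $k_j$ and $\lambda_a$. The Bethe vectors for all $N,M$, together with their $so_4$ descendants, form an orthogonal eigenbasis of the Fock space.} The coupling is not assumed to be generic. We also treat odd $L$, twisted boundary conditions, and complex parameters.

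\bigskip

The proof has three steps. First, we compare the Lieb--Wu equations with a system that is symmetric in spin and charge. That system has no solutions at infinity, so B\'ezout's theorem counts its solutions. Second, we prove the norm formula. We regard the scalar product as a polynomial in $N$ auxiliary variables, and deduce from orthogonality on long chains that the Hessian divides this polynomial. Third, the norm formula identifies the scalar product with the Grothendieck residue on the set of solutions. This forces the Bethe vectors to be independent.

Several ideas come from earlier work. The use of a second Baxter polynomial to handle singular solutions is taken from \cite{PS, MTV1}. The symmetric system is suggested by the complementary solutions of Woynarovich \cite{W} and by the $su(2|2)$ $Q$-systems of \cite{CCMT, EV}. Treating $e^{ik_jL}$ and its derivative as independent variables is the method of Korepin \cite{K}. The comparison of the space of states with functions on the solution scheme follows \cite{MTV1, MTV2}. The deduction of non-degeneracy from positivity of the norm is in \cite[Section 7]{MV}.

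\bigskip

In Section 2 we define the model, the wave function and the polynomial equations. Solutions are counted in Section 3. The norm formula and orthogonality are proved in Section 4. In Section 5 we extend the Bethe vector to singular solutions. Completeness is proved in Section 6.

\section{Bethe Vectors}

\subsection{The Hubbard model}
Fix $L\ge2$. The parameters of the model are
\[
\ga=(h,g_1,g_2)\in\Gamma=(\C^\times)^3 .
\]
Let $\F$ be the Fock space of fermions $c_{x,s}$, $1\le x\le L$, $s=1,2$. Let $H_\ga$ be the operator \eqref{H} with $n_{x,s}=c^\dagger_{x,s}c_{x,s}$ and
\[
U=2h,\qquad c_{L+1,s}=g_sc_{1,s},\qquad c^\dagger_{L+1,s}=g_s^{-1}c^\dagger_{1,s}.
\]
The periodic chain has $g_1=g_2=1$. We call $\ga$ {\it real} if $h\in\mathbb R$ and $|g_1|=|g_2|=1$.

Let $(\,,\,)$ be the bilinear form for which the occupation number basis is orthonormal. The transpose of $H_\ga$ is $H_{\ga^*}$, where $\ga^*=(h,g_1^{-1},g_2^{-1})$. The Hermitian norm is $\|\psi\|^2=(\bar\psi,\psi)$.

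Let $\F_{N,M}$ be the subspace with $N$ particles, $M$ of which have $s=2$. Its elements are antisymmetric functions $\psi:\{1,\dots,L\}^N\to(\C^2)^{\otimes N}$, where a permutation acts on both the arguments and the tensor factors. In these terms $(\phi,\psi)=\frac1{N!}\sum_{\bx}\phi(\bx)^T\psi(\bx)$. We assume throughout that
\[
0\le 2M\le N\le L .
\]
The other sectors reduce to these by spin reversal and the particle-hole transformation, which change only the twists $g_1,g_2$ and add a constant to the energy.

Set
\[
\ka=\frac{g_2}{g_1},\qquad \tilde\ka=\frac{(-1)^L}{g_1g_2},\qquad
e=\sum_xc^\dagger_{x,1}c_{x,2},\qquad \eta=\sum_x(-1)^xc_{x,2}c_{x,1}.
\]
The operators $e$ and $\eta$ are the raising operators of two commuting copies of $sl_2$. The weights of $\F_{N,M}$ for these copies are $N-2M$ and $L-N$. If $\ka=1$, then $[H_\ga,e]=0$. If $\tilde\ka=1$, then $[H_\ga,\eta]=-U\eta$, see \cite{YZ}.

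Let $\Sing_\ga\F_{N,M}$ consist of the vectors that are killed by $e$ if $\ka=1$, and by $\eta$ if $\tilde\ka=1$. Put $\delta=1$ if $\ka=1$ and $\delta=0$ otherwise. Define $\tilde\delta$ from $\tilde\ka$ in the same way, and put
\[
d=N-M+\delta,\qquad \tilde d=L-N+M+\tilde\delta .
\]
The representation theory of $sl_2$ gives
\begin{align}
\dim\Sing_\ga\F_{N,M}&=\sum_{i=0}^{\delta}\sum_{j=0}^{\tilde\delta}(-1)^{i+j}\binom L{M-i-j}\binom L{N-M+i-j}\notag\\
&=\binom{d+\tilde d}{M}\frac{L!}{d!\,\tilde d!}\,(N-2M+1)^\delta\,(L-N+1)^{\tilde\delta}.\label{dim}
\end{align}

\subsection{The Lieb--Wu equations and the master function}
Let $\bz\in(\C^\times)^N$ and $\bt\in\C^M$, and set $v_j=z_j-z_j^{-1}$. The variables of the Introduction are given by $z_j=e^{ik_j}$ and $t_a=2i\lambda_a$. We call $(\bz,\bt)$ {\it regular} if the $z_j$ are distinct, the $t_a$ are distinct, $t_a-t_b\ne2h$, and $t_a-v_j\neq\pm h$. Set
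\[
A_j=\frac{z_j^L}{g_1}\prod_{a=1}^M\frac{v_j-t_a+h}{v_j-t_a-h},\qquad
B_a=\frac1\ka\prod_{j=1}^N\frac{t_a-v_j+h}{t_a-v_j-h}\prod_{b\ne a}\frac{t_a-t_b-2h}{t_a-t_b+2h}.
\]
{\it The Lieb--Wu equations} are
\begin{equation}\label{LW}
A_1=\dots=A_N=1,\qquad B_1=\dots=B_M=1 .
\end{equation}
The form $\sum\log A_j\,dv_j+\sum\log B_a\,dt_a$ is closed. A local primitive $\Phi$ is called {\it the master function}. We use the determinant
\[
G=\det\frac{\partial(\log A_1,\dots,\log A_N,\log B_1,\dots,\log B_M)}{\partial(\log z_1,\dots,\log z_N,t_1,\dots,t_M)} .
\]
Wherever $\bv,\bt$ are local coordinates, $G=\prod_j(z_j+z_j^{-1})\cdot{\rm Hess}_{\bv,\bt}\,\Phi$.

\subsection{The wave function}
The material of this subsection is classical, see \cite{LW} and \cite[Chapter 3]{EFGKK}. Define $\xi(\bv,\bt)\in(\C^2)^{\otimes N}$ as follows. Its component with $s=2$ in the places $m_1<\dots<m_M$ and $s=1$ elsewhere is
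\begin{equation}\label{xi}
\operatorname{Sym}_{\bt}\Bigl[\ \prod_{a<b}\frac{t_a-t_b+2h}{t_a-t_b}\ \prod_{a=1}^M\ \prod_{j<m_a}(t_a-v_j+h)\prod_{j>m_a}(t_a-v_j-h)\Bigr],
\end{equation}
where $\operatorname{Sym}_{\bt}$ is the sum over permutations of $\bt$. The remaining components are zero. This is the Bethe vector of the inhomogeneous XXX chain. It is a polynomial in $\bv,\bt,h$. Set
\[
\mathcal N=(2h)^{-M}\prod_{a,j}\bigl(h^2-(t_a-v_j)^2\bigr)\prod_{a<b}\Bigl(1-\frac{4h^2}{(t_a-t_b)^2}\Bigr).
\]

\begin{theorem}[\cite{K, TF}]\label{XXX}
Let $(\bz,\bt)$ be regular and $B_1=\dots=B_M=1$. Then
\[
\xi(-\bv,-\bt)^T\xi(\bv,\bt)=\mathcal N\,\det\Bigl(\frac{\partial\log B_a}{\partial t_b}\Bigr).
\]
If $\ka=1$, then $\xi(\bv,\bt)$ is a singular vector of the $sl_2$-module $(\C^2)^{\otimes N}$.
\end{theorem}

For $\sigma$ in the symmetric group $\Sigma_N$ write $\bv_\sigma=(v_{\sigma(1)},\dots,v_{\sigma(N)})$ and $\bz_\sigma^{\bx}=\prod_jz_{\sigma(j)}^{x_j}$. {\it The wave function} $\psi(\bz,\bt)$ is the antisymmetric function on $\Z^N$ given for $x_1\le\dots\le x_N$ by
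\begin{equation}\label{psi}
\psi(\bz,\bt)(\bx)=\sum_{\sigma\in\Sigma_N}\sgn(\sigma)\,\bz_\sigma^{\bx}\ \xi(\bv_\sigma,\bt).
\end{equation}
We use the same symbol for its restriction to $\{1,\dots,L\}^N$, which lies in $\F_{N,M}$.

We also need an operator form of \eqref{psi}. Let $\mathsf P_i$ be the flip of the factors $i,i+1$, and let $Y_i(u)=(u\mathsf P_i-2h)/(u-2h)$. By the Yang--Baxter equation there are operators $Y_\sigma(\bz)$ such that $Y_{\rm id}=1$ and $Y_{\sigma\cdot(i,i+1)}=Y_i(v_{\sigma(i)}-v_{\sigma(i+1)})Y_\sigma$. They satisfy
\[
Y_\sigma(\bz^{-1})^T\,Y_\sigma(\bz)=1,\qquad \xi(\bv_\sigma,\bt)=Y_\sigma(\bz)\,\xi(\bv,\bt).
\]
Thus $\psi(\bz,\bt)=\Psi_{\bz}\,\xi(\bv,\bt)$, where $\Psi_{\bz}(\bx)=\sum_\sigma\sgn(\sigma)\bz_\sigma^{\bx}Y_\sigma(\bz)$ for $x_1\le\dots\le x_N$, and $\Psi_{\bz}$ is extended by antisymmetry.

On the infinite lattice the hamiltonian is minus the sum of the $2N$ unit shifts plus $U\sum_{i<j}\delta_{x_i,x_j}$. For every $\xi_0\in(\C^2)^{\otimes N}$ the function $\Psi_{\bz}\xi_0$ satisfies its eigenvalue equation with eigenvalue
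\[
E(\bz)=-\sum_{j=1}^N(z_j+z_j^{-1}).
\]

A regular solution of \eqref{LW} satisfies
\begin{equation}\label{cyc}
z_1^L\ \xi_{s_2\dots s_Ns_1}(v_2,\dots,v_N,v_1,\bt)=g_{s_1}\,\xi_{s_1\dots s_N}(v_1,\dots,v_N,\bt),
\end{equation}
and the same holds after any permutation of $\bz$. Indeed, term by term in \eqref{xi}, this is the equation $A_1=1$ if $s_1=1$ and an equation $A_1B_a=1$ if $s_1=2$. Formula \eqref{cyc} gives the boundary condition, so $H_\ga\psi(\bz,\bt)=E(\bz)\psi(\bz,\bt)$. The point $(\bz^{-1},-\bt)$ is then a regular solution for $\ga^*$ with the same energy.

\subsection{The polynomial form of the equations}
We embed $\C[v]$ in $\C[z^{\pm1}]$ by $v=z-z^{-1}$, and write $f^\pm(v)=f(v\pm h)$. To $(\bz,\bt)\in(\C^\times)^N\times\C^M$ we assign
\[
P(z)=\prod_j(z-z_j),\qquad Q(v)=\prod_a(v-t_a),\qquad \Pi(v)=\prod_j(v-v_j).
\]
Note that $P(z)P(-z^{-1})=P(0)\,\Pi(v)$.

We call the pair $p=(P,Q)$ {\it a solution} if there is a polynomial $Q_2\in\C[v]$, coprime to $Q_1=Q$, such that
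\begin{equation}\label{poly}
\ka\,Q_1^+Q_2^--Q_1^-Q_2^+=\Pi,\qquad z^LQ_s^+\equiv g_sQ_s^-\pmod P,\quad s=1,2 .
\end{equation}

The polynomial $Q_2$ does not depend continuously on $\ka$ at $\ka=1$, so we use other coordinates. Write $Q_2=FQ+R$ with $\deg R<M$, and set $S=\ka F^--F^+$. Every polynomial $S$ arises from some $F$. Put
\begin{gather*}
W_\ka(Q,R,S)=\ka\,Q^+R^--Q^-R^++Q^+Q^-S,\\
C_1=z^LQ^+-g_1Q^-,\qquad C_2=z^LR^+-g_2R^--g_1Q^-S .
\end{gather*}
Since $z^LQ_2^+-g_2Q_2^-=C_2+F^+C_1$, equations \eqref{poly} become
\begin{equation}\label{poly2}
\Pi=W_\ka(Q,R,S),\qquad C_1\equiv C_2\equiv0\pmod P ,
\end{equation}
with $R$ coprime to $Q$. Here $S$ is the quotient of $\Pi$ by $Q^+Q^-$, so it is monic of degree $N-2M$. The polynomial $R$ is also determined by $p$, because no non-zero proper fraction $f$ satisfies $\ka f^-=f^+$. We have the identity
\begin{equation}\label{syz}
R^+C_1-Q^+C_2=g_1W_\ka(Q,R,S).
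\end{equation}

\begin{lemma}\label{regular}
For regular $(\bz,\bt)$, the pair $(P,Q)$ is a solution if and only if \eqref{LW} holds.
\end{lemma}

\begin{proof}
The $2M$ points $t_a\pm h$ are distinct. Hence $\Pi=W_\ka(Q,R,S)$ for some $S$ if and only if
\begin{equation}\label{values}
\Pi(t_a+h)=\ka\,Q(t_a+2h)R(t_a),\qquad \Pi(t_a-h)=-Q(t_a-2h)R(t_a)
\end{equation}
for all $a$. Such an $R$ exists if and only if all $B_a=1$, and then $R(t_a)\neq0$. The congruence for $C_1$ says that all $A_j=1$. It implies the congruence for $C_2$ by \eqref{syz}.
\end{proof}

The substitution $(\bz,\bt)\mapsto(\bz^{-1},-\bt)$ sends a solution $p$ for $\ga$ to a solution $p^*$ for $\ga^*$. It replaces $Q_2(v)$ by $\pm\ka\,Q_2(-v)$.

\medskip\noindent
{\bf Example.} Let $L=N=4$, $M=2$, $g_1=g_2=-1$, and let $y^2+2hy=2$. Then
\[
P=(z^2-1)(z^2-yz+1),\qquad Q=v^2-h^2,\qquad Q_2=\frac{v\,(4+5h^2-y^2-v^2)}{2h}
\]
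satisfy \eqref{poly}. These two solutions are not regular for any $h$, and the function \eqref{psi} vanishes at them. By Theorem \ref{complex thm} they nevertheless give eigenvectors, with energies $U\pm\sqrt{U^2+8}$.

\section{The Number of Solutions}

\subsection{The scheme of solutions}
The quadruples $(P,Q,R,S)$ as above, with $P(0)\neq0$ and $R$ coprime to $Q$, form an open subset of $\C^{2N}$. Write $\alpha Q+\beta R=1$ with $\deg\beta<M$. Let $C$ be the polynomial in $z$ of degree less than $N$ that is congruent to $\alpha^+C_1+\beta^+C_2$ modulo $P$. Let $D=\Pi-W_\ka(Q,R,S)$.

By \eqref{syz}, modulo $P$ and the coefficients of $D$ we have $C_1\equiv Q^+C$ and $C_2\equiv R^+C$. So \eqref{poly2} is equivalent to the vanishing of the $2N$ coefficients of $C$ and $D$. Let $\X\subset\Gamma\times\C^{2N}$ be the scheme defined by these equations, and let $\X_\ga$ be its fiber over $\ga$. Let $J$ be the Jacobian of the equations with respect to the coefficients of $P,Q,R,S$. A solution is {\it non-degenerate} if $J\ne0$ there.

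Denote by $\Delta$ the Vandermonde determinant, and set
\[
\rho=\prod_{a<b}\bigl((t_a-t_b)^2-4h^2\bigr),\qquad \operatorname{Res}(Q,R)=\prod_aR(t_a).
\]

\begin{lemma}\label{jac}
At a regular solution, with a sign depending only on $N$ and $M$,
\[
J=\pm\,\frac{\prod_jz_j^{L-1}\ \prod_a\Pi(t_a+h)\Pi(t_a-h)}{(2h)^M\rho\ \Delta(\bz)^2\Delta(\bt)^2\operatorname{Res}(Q,R)}\ G .
\]
\end{lemma}

\begin{proof}
Use the coordinates $\bz$, $\bt$, $r_a=R(t_a)$ and $S$. The standard volume form on $\C^{2N}$ is $\pm\Delta(\bz)\,d\bz\,d\bt\,d\boldsymbol r\,dS$.

Replace the coefficients of $C$ by the values $C(z_j)$. Replace the coefficients of $D$ by the values $D(t_a\pm h)$ and the coefficients of the quotient of $D$ by $Q^+Q^-$. At a solution these changes multiply the Jacobian by $\pm\Delta(\bz)$ and $\pm(2h)^M\rho\,\Delta(\bt)^2$, respectively.

The quotient is $-S$ plus a function of $\bz,\bt$. By \eqref{values},
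\[
dD(t_a+h)\wedge dD(t_a-h)=\pm\,\Pi(t_a+h)\Pi(t_a-h)\ d\log B_a\wedge d\log r_a .
\]
Modulo the coefficients of $D$ we have $C(z_j)=z_j^L(1-A_j^{-1})$, and the differential of this function at a solution is $z_j^L\,d\log A_j$. Multiplying these contributions gives the formula.
\end{proof}

\subsection{A system symmetric in spin and charge}
Let $T\in\C[v]$ be the monic polynomial of degree $L$ with $T=z^L+(-z)^{-L}$. Consider tuples $(Q,R,S,\tilde R,\tilde S)$, where $Q,S,\tilde S$ are monic of degrees $M$, $N-2M$, $L-N$, and $\deg R,\deg\tilde R<M$. Impose two conditions:
\begin{enumerate}
\item[(a)] the remainder of $R\tilde R+g_1$ on division by $Q$ is zero;
\item[(b)] the quotient of
\[
W_\ka(Q,R,S)\,W_{\tilde\ka}(Q,\tilde R,\tilde S)+g_1\bigl(\ka\tilde\ka\,(Q^+)^2+(Q^-)^2\bigr)
\]
on division by $Q^+Q^-$ is $T$.
\end{enumerate}
These are $M+L$ equations in $M+L$ unknowns. They define a scheme $\Y$ over $\Gamma$ with fibers $\Y_\ga$.

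\begin{lemma}\label{bezout}
For every $\ga$ the scheme $\Y_\ga$ is finite of length $\dim\Sing_\ga\F_{N,M}$.
\end{lemma}

\begin{proof}
Recover $F$ from $S$, with the normalization $F(0)=0$ if $\ka=1$. Then $F$ has degree $d-M$ and a fixed leading coefficient, and passing from $S$ to $F$ is an affine change of coordinates. Put $Q_2=FQ+R$. Define $\tilde F$ and $\tilde Q_2=\tilde FQ+\tilde R$ in the same way.

Give $v$ weight $1$. Give the unknown coefficients the weights that make $Q,Q_2,\tilde Q_2$ homogeneous of weights $M,d,\tilde d$. These weights are positive, and their product is
\[
M!\cdot\frac{d!}{(N-2M+1)^\delta}\cdot\frac{\tilde d!}{(L-N+1)^{\tilde\delta}} .
\]
The top weight part of $W_\ka(Q,R,S)=\ka Q^+Q_2^--Q^-Q_2^+$ is
\[
w_\ka(Q,Q_2)=\begin{cases}(\ka-1)\,QQ_2,&\ka\ne1,\\ 2h\,(Q'Q_2-QQ_2'),&\ka=1.\end{cases}
\]
Equations (a) have weights $d+\tilde d-M+1,\dots,d+\tilde d$, and equations (b) have weights $1,\dots,L$. Their top weight parts say that $Q$ divides $Q_2\tilde Q_2$, and that the quotient of $w_\ka(Q,Q_2)\,w_{\tilde\ka}(Q,\tilde Q_2)$ by $Q^2$ is $v^L$.

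We show that the top weight parts have only the zero solution. The first condition lets us write $Q=ab$, $Q_2=ba_2$, $\tilde Q_2=ab_2$. The second then reads
\[
w_\ka(a,a_2)\ w_{\tilde\ka}(b,b_2)=v^L .
\]
So $w_\ka(a,a_2)$ is a monomial. If $\ka\ne1$, then $a$ and $a_2$ are monomials. If $\ka=1$, the degree of the Wronskian of $a,a_2$ equals its order at $0$. Hence the two degrees that occur in the span of $a,a_2$ equal the two orders at $0$, and the span has a basis of monomials. Since $\deg a<\deg a_2$, the polynomial $a$ is a monomial and $a_2/a$ is a monomial plus a constant.

In both cases $Q_2/Q=a_2/a$ is a polynomial. Thus $R=0$, and $F$ is a monomial by its normalization. The same argument applies to $b,\tilde R,\tilde F$. So all the unknown coefficients vanish.

By the weighted B\'ezout theorem, $\Y_\ga$ is finite. Its length is the product of the weights of the equations divided by the product of the weights of the unknowns. This is the number \eqref{dim}.
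\end{proof}

\begin{lemma}\label{pi}
There is a proper map $\pi:\X\to\Y$ over $\Gamma$ that has finite fibers and preserves $Q,R,S$.
\end{lemma}

\begin{proof}
Take a solution. Let $\tilde R,A\in\C[v]$ satisfy $\tilde RQ_2-AQ=-g_1$ and $\deg\tilde R<M$. Then (a) holds. With a new variable $y$, put
\[
f_1=Q^++yQ_2^+,\quad f_2=Q^-+\ka yQ_2^-,\quad \tilde f_1=\tilde R^++yA^+,\quad \tilde f_2=\tilde R^-+\ka yA^- .
\]
By \eqref{poly}, $P$ divides $z^Lf_1-g_1f_2$. Multiply this expression by its image under $z\mapsto-z^{-1}$. Since $\ka\tilde\ka=(-1)^Lg_1^{-2}$, we obtain
\begin{equation}\label{Xi}
Tf_1f_2-g_1(\ka\tilde\ka f_1^2+f_2^2)=\Pi\ \Xi,\qquad \Xi\in\C[v,y].
\end{equation}
The linear polynomials $f_1,f_2$ in $y$ have determinant $\Pi$. By Cramer's rule,
\[
\Pi\tilde f_1\in g_1f_2+\C[v]f_1,\qquad \Pi\tilde f_2\in-\ka g_1f_1+\C[v]f_2 .
\]
Therefore $\Xi-\tilde\ka f_1\tilde f_2+f_2\tilde f_1=\tilde Sf_1f_2$ for some $\tilde S\in\C(v)$. Both $f_1$ and $f_2$ are primitive over $\C[v]$, since $Q,Q_2$ are coprime. By Gauss's lemma $\tilde S$ is a polynomial.

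Setting $y=0$ gives $\Xi|_{y=0}=W_{\tilde\ka}(Q,\tilde R,\tilde S)$. By \eqref{Xi}, $\tilde S$ is monic of degree $L-N$ and (b) holds. The polynomials $\tilde R,\tilde S$ depend continuously on the solution, and this defines $\pi$.

On $\Y$ the polynomials $Q,R$ are coprime by (a). A point of $\Y$ determines $\Pi$, and hence determines $P$ up to finitely many choices. If $\Pi$ stays bounded, the $z_j$ stay in a compact subset of $\C^\times$. Thus $\pi$ is proper with finite fibers.
\end{proof}

\subsection{Solutions at weak coupling}\label{weak}
Choose $g_1\ne g_2$ on the unit circle with $g_sg_{s'}\neq(-1)^L$ for all $s,s'$. Choose distinct $L$-th roots $\zeta_1,\dots,\zeta_M$ of $g_2$ and distinct $L$-th roots $\zeta_{M+1},\dots,\zeta_N$ of $g_1$. Up to order there are $\binom LM\binom L{N-M}$ choices. The function $z-z^{-1}$ takes distinct values at the $2L$ roots of $g_1$ and $g_2$, and its derivative does not vanish there.

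Substitute $t_a=v_a+h\tau_a$. At $h=0$ the equation $B_a=1$ becomes $(\tau_a+1)/(\tau_a-1)=\ka$. By the implicit function theorem, the equations $B_a=1$ have a holomorphic solution $\bt(\bz)$. It is defined for $\bz$ in a fixed polydisc around $\boldsymbol\zeta$, for small $h$, and for twists close to the chosen ones. Define
\[
\La_j(\bz)=g_1\prod_a\frac{v_j-t_a(\bz)-h}{v_j-t_a(\bz)+h}.
\]
These functions do not involve $L$, and the remaining equations are $z_j^L=\La_j(\bz)$. At $h=0$ we have $\La_j=g_2$ for $j\le M$ and $\La_j=g_1$ for $j>M$. Hence for small $h\neq0$ there is a regular solution with $\bz$ close to $\boldsymbol\zeta$ and with $G\ne0$.

Set $\Theta_{ji}=\partial\log\La_j/\partial\log z_i$. For $j>M$ we have
\[
\log\La_j=\log g_1-2h\sum_{i\le M}\frac1{v_j-v_i}+O(h^2).
\]
The matrix $\partial\log\La_j/\partial v_i$ is symmetric, as one sees by restricting $d\Phi$ to $\bt=\bt(\bz)$. So for small $h\ne0$,
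\begin{equation}\label{connected}
\Theta_{ij}\Theta_{ji}\neq0\qquad\text{for }i\le M<j .
\end{equation}

Let $\Gamma_0\subset\Gamma$ be a small non-empty open set on which all of this holds for every choice of $\boldsymbol\zeta$.

\begin{lemma}\label{weak lemma}
For $\ga\in\Gamma_0$ the solutions just constructed are all the solutions. The schemes $\X_\ga$ and $\Y_\ga$ are reduced, and $\pi$ is a bijection between them.
\end{lemma}

\begin{proof}
The constructed solutions have different polynomials $\Pi$, so their images in $\Y_\ga$ are distinct. By Lemma \ref{bezout} these images exhaust $\Y_\ga$, and $\Y_\ga$ is reduced. At each of them $Q$ and $\Pi$ determine $v_j$ and $z_j^L$. They determine $z_j$, because $z_j^L\ne(-z_j)^{-L}$. Finally, $J\neq0$ by Lemma \ref{jac}.
\end{proof}

\subsection{The count for arbitrary parameters}

\begin{lemma}\label{dense}
The scheme $\X$ is reduced. The points lying over $\Gamma_0$ are Zariski dense in $\X$ and in $\X\times_\Gamma\X$.
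\end{lemma}

\begin{proof}
By the count of equations, every irreducible component of either scheme has dimension at least $3$. The fibers over $\Gamma$ are finite by Lemmas \ref{bezout} and \ref{pi}. So every component has dimension $3$ and dominates $\Gamma$, which proves density. The scheme $\X$ is a complete intersection and is generically reduced by Lemma \ref{weak lemma}. Hence it is reduced.
\end{proof}

\begin{theorem}\label{count}
For every $\ga\in\Gamma$ the scheme $\X_\ga$ is finite of length $\dim\Sing_\ga\F_{N,M}$.
\end{theorem}

\begin{proof}
Consider the set of $\ga'$ for which $\X_{\ga'}$ and $\Y_{\ga'}$ are reduced and $\pi$ is a bijection between them. It is constructible and contains $\Gamma_0$, so it is dense. Let $\ga'$ tend to $\ga$ within this set.

Both $\X_\ga$ and $\Y_\ga$ are finite and are given by as many equations as unknowns. So the length of $\X_\ga$ is the number of points of $\X_{\ga'}$ that tend to $\X_\ga$, and likewise for $\Y$. Since $\pi$ is proper, the two numbers are equal. Now apply Lemma \ref{bezout}.
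\end{proof}

\section{Norms of Bethe Vectors and Hessians}

\subsection{Scalar products on an interval}
In this subsection $h$ is fixed and the length $\ell\geq1$ varies. For $\bz,\bw\in(\C^\times)^N$ set
\[
K_\ell(\bz,\bw)=\frac1{N!}\sum_{\bx\in\{1,\dots,\ell\}^N}\Psi_{\bw^{-1}}(\bx)^T\,\Psi_{\bz}(\bx).
\]
We work on the open set where all $Y_\sigma(\bz^{\pm1})$ and $Y_\sigma(\bw^{\pm1})$ are defined. Write $z_I=\prod_{i\in I}z_i$.

\begin{lemma}\label{sum}
There are unique rational matrix functions $K_{I,I'}$, independent of $\ell$, such that
\[
K_\ell(\bz,\bw)=\sum_{|I|=|I'|}K_{I,I'}(\bz,\bw)\,(z_I/w_{I'})^\ell .
\]
They have at most simple poles on the hypersurfaces $z_i=w_j$, and no other poles.
\end{lemma}

\begin{proof}
Uniqueness holds because the monomials $z_I/w_{I'}$ are distinct. Split the sum over $\bx$ according to the order of the coordinates and their coincidences. Then use the formula
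\[
\sum_{1\le x_1<\dots<x_r\le\ell}y_1^{x_1}\cdots y_r^{x_r}
=u_0\cdots u_r\sum_{i=0}^r\frac{u_i^\ell}{\prod_{m\ne i}(u_i-u_m)},\qquad u_i=y_{i+1}\cdots y_r .
\]
This gives the expansion, with at most simple poles on the irreducible hypersurfaces $z_I=w_{I'}$. We exclude those with $|I|\ge2$ by induction on $N$.

By the eigenvalue equations and summation by parts, $(E(\bz)-E(\bw))K_\ell$ is a linear combination of boundary terms
\[
\sum_{\bx'\in\{1,\dots,\ell\}^{N-1}}\Psi_{\bw^{-1}}(m',\bx')^T\,\Psi_{\bz}(m,\bx'),\qquad \{m,m'\}=\{0,1\}\ \text{ or }\ \{\ell,\ell+1\}.
\]
If $m\le\min\bx'$, then
\[
\Psi_{\bz}(m,\bx')=\sum_i(-1)^{i-1}z_i^m\,\bigl(1\otimes\Psi_{\bz\setminus z_i}(\bx')\bigr)Y_{\sigma_i}(\bz),
\]
where $\sigma_i$ moves $z_i$ to the first place. There is a similar formula for $m\ge\max\bx'$. So each boundary term is a combination of the operators $K_\ell(\bz\setminus z_i,\bw\setminus w_j)$, multiplied by $(z_i/w_j)^\ell$ at the right end. The coefficients are regular and independent of $\ell$.

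By induction, $(E(\bz)-E(\bw))K_{I,I'}$ has poles only on $z_i=w_j$. The function $E(\bz)-E(\bw)$ does not vanish identically on any hypersurface $z_I=w_{I'}$ with $|I|\ge2$. The lemma follows.
\end{proof}

Replace $z_j^\ell$ and $w_j^\ell$ by independent variables $\mu_j,\nu_j\in\C^\times$, and set
\[
K(\bz,\bw;\mu,\nu)=\sum K_{I,I'}(\bz,\bw)\,\mu_I/\nu_{I'},\qquad X_j=\frac{\mu_j/\nu_j-1}{z_j/w_j-1}.
\]

\begin{lemma}\label{affine}
Let $0\le n\le N$. Consider the open set where $z_i=w_j$ is allowed only for $i=j\le n$. On this set $K$ can be written as a polynomial in $X_1,\dots,X_n$, of degree at most one in each, whose coefficients are regular functions of $\bz,\bw,\mu,\nu$. If $n=N$, the coefficient of $X_1\cdots X_N$ at $\bz=\bw$, $\mu=\nu$ is the identity operator.
\end{lemma}

\begin{proof}
By Lemma \ref{sum} the function $K\prod_{j\le n}(z_j/w_j-1)$ is regular. Fix $j\le n$. Let $z_j=w_j$, and let $\bz,\bw$ satisfy no other multiplicative relation. The function vanishes at $(\mu,\nu)=(\bz^\ell,\bw^\ell)$ for all $\ell$, because $K_\ell$ is regular. These points are Zariski dense in $\{\mu_j=\nu_j\}$. Thus the function lies in the ideal $(z_j/w_j-1,\ \mu_j/\nu_j-1)$.

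These $n$ ideals are generated by disjoint sets of coordinates, so their intersection is their product. This proves the first statement.

For the second, take $\bz=\bw$ on the unit torus with multiplicatively independent coordinates. In $K_\ell(\bz,\bz)$ the terms with equal permutations contribute $\ell^N$, and the other terms contribute $O(\ell^{N-1})$. On the other hand, $K_\ell(\bz,\bz)$ is the value of our polynomial at $X_j=\ell$ and $\mu=\nu=\bz^\ell$. Every point of the unit torus is a limit point of the sequence $\bz^\ell$. So the top coefficient is the identity.
\end{proof}

\subsection{The norm formula}

\begin{theorem}\label{norm thm}
Let $\ga\in\Gamma$ and let $(\bz,\bt)$ be a regular solution of the Lieb--Wu equations. Then
\[
\bigl(\psi(\bz^{-1},-\bt),\ \psi(\bz,\bt)\bigr)=\mathcal N\,G .
\]
If $(\bw,\bt')$ is a regular solution that is not a reordering of $(\bz,\bt)$, then
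\[
\bigl(\psi(\bw^{-1},-\bt'),\ \psi(\bz,\bt)\bigr)=0 .
\]
\end{theorem}

\begin{proof}
For $M=0$ the wave functions are Slater determinants and $G=L^N$, so the theorem is clear. Let $M\ge1$. By Lemma \ref{dense} we may assume that $\ga\in\Gamma_0$.

Take two solutions from Section \ref{weak}, possibly equal, with momenta $\bz^0$ and $\bw^0$. They come with functions $\bt(\bz),\La(\bz)$ and $\bt'(\bw),\La'(\bw)$, defined on polydiscs centered on the unit torus. Let $\bv'=\bw-\bw^{-1}$ and set
\[
\mathcal S(\bz,\bw;\mu,\nu)=\xi(-\bv',-\bt'(\bw))^T\ K(\bz,\bw;\mu,\nu)\ \xi(\bv,\bt(\bz)).
\]
We first show that
\begin{equation}\label{zero}
\mathcal S(\bz,\bw;\La(\bz),\La'(\bw))=0
\end{equation}
identically.

Take $\bz,\bw$ on the unit torus with $E(\bz)\ne E(\bw)$ and $z_i\ne w_j$ for all $i,j$. The equations $z_j^\ell=\La_j$ can be written as $\log z_j=(2\pi i\,m_j+\log\La_j)/\ell$ with $m_j\in\Z$. By the contraction principle they have solutions $\bz^{(\ell)}$ that tend to $\bz$ as $\ell\to\infty$. Choose $\bw^{(\ell)}\to\bw$ in the same way.

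At $(\bz^{(\ell)},\bw^{(\ell)})$ the left side of \eqref{zero} is the pairing of an eigenfunction of $H_{\ga^*}$ with an eigenfunction of $H_\ga$ on the chain of length $\ell$. For large $\ell$ the eigenvalues differ, so the pairing is zero. Hence \eqref{zero} holds on an open subset of the product of the unit tori, and therefore everywhere.

Renumber the coordinates so that $z_j^0=w_j^0$ for $j\le n$ and there are no other coincidences. Then $n=N$ exactly when the two solutions are equal. Write $\mathcal S$ as in Lemma \ref{affine}, and evaluate the coefficients at $\bz^0,\bw^0$, $\mu=(\bz^0)^L$, $\nu=(\bw^0)^L$. We get a polynomial $f(X_1,\dots,X_n)$ of degree at most one in each variable. The pairing to be computed is $f(L,\dots,L)$.

In \eqref{zero} put $\bw=\bw^0$ and $z_j=z_j^0\exp(s\epsilon_j)$ with all $\epsilon_j\ne0$, and let $s\to0$. Then $X_j$ tends to $(\Theta\epsilon)_j/\epsilon_j$, where $\Theta=\Theta(\bz^0)$. So $f$ vanishes at every $X\in\C^N$ for which $\operatorname{diag}(X)-\Theta$ has a null vector without zero coordinates.

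The polynomial $\mathcal D(X)=\det(\operatorname{diag}(X)-\Theta)$ is irreducible. Indeed, a factorization would split the variables into two groups. For $i,j$ in different groups, the coefficient of $\prod_{m\ne i,j}X_m$ would give $\Theta_{ij}\Theta_{ji}=0$. This is impossible, because the graph with the edges \eqref{connected} is connected.

At a generic point of $\mathcal D=0$ the adjugate matrix therefore has rank one and non-zero diagonal entries $\partial\mathcal D/\partial X_j$. So the null vector has no zero coordinates, and $f$ vanishes there. Hence $\mathcal D$ divides $f$.

If $n<N$, then $f$ does not depend on $X_N$, so $f=0$. If $n=N$, then $f$ is a constant multiple of $\mathcal D$, and by Lemma \ref{affine} the constant is $\xi(-\bv,-\bt)^T\xi(\bv,\bt)$. By Theorem \ref{XXX} the pairing equals
\[
\mathcal N\,\det\Bigl(\frac{\partial\log B_a}{\partial t_b}\Bigr)\det(L-\Theta).
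\]
The matrix $L-\Theta$ is the Schur complement of the block $\partial\log B/\partial\bt$ in the matrix defining $G$. So the pairing is $\mathcal NG$.
\end{proof}

\section{Bethe Vectors at Singular Solutions}

\subsection{Regularity}
At a regular solution $p$ define {\it the Bethe vector}
\[
\omega(p)=\frac{\psi(\bz,\bt)}{\Delta(\bz)\,\rho}\ \in\F_{N,M}.
\]
It does not depend on the order of the roots of $P$ and $Q$.

\begin{lemma}\label{divide}
Let $f$ be a polynomial in $h,\bz^{\pm1},\bt$ that is skew-symmetric in $\bz$ and symmetric in $\bt$. Assume that $f$ vanishes whenever $t_a=v_j+h$ and $t_b=v_j-h$ for some $j$ and $a\ne b$. Then $f/(\Delta(\bz)\rho)$ extends to a regular function on $\X$.

Assume in addition that $f$ vanishes at all regular points that satisfy $B_1=\dots=B_M=1$ with $\ka=1$. Then the extension is divisible by $\ka-1$.
\end{lemma}

\begin{proof}
The ring $\C[\bz^{\pm1}]$ is free of rank $2^NN!$ over the ring of symmetric polynomials in $\bv$. Using a basis $b_m$, write
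\[
f/\Delta(\bz)=\sum_mb_m(\bz)\,f_m(h,\Pi,Q),
\]
where the $f_m$ are polynomials in $h$ and the coefficients of $\Pi,Q$. Call $\Pi$ {\it unramified} if its roots are simple and different from $\pm2i$. Such a $\Pi$ has $2^NN!$ preimages $\bz$, and if $f$ vanishes at all of them, then all $f_m$ vanish.

Among the pairs for which $\Pi,Q^+,Q^-$ have a common root, those with $\Pi$ unramified are dense. So the $f_m$ vanish on all such pairs. Now substitute $\Pi=W_\ka(Q,R,S)$. A common root of $Q^+$ and $Q^-$ is then automatically a root of $\Pi$. Hence the resulting polynomials in $h,\ka,Q,R,S$ vanish on $\rho=0$. Since $\rho$ is square-free, they are divisible by $\rho$. Averaging the $b_m$ over $\Sigma_N$ gives the required function on $\X$.

For $\ka=1$ and generic $Q,R,S$ the polynomial $W_1(Q,R,S)$ is unramified, as one sees by taking $R=0$. The corresponding points $(\bz,\bt)$ are regular and satisfy $B_a=1$ by \eqref{values}. So under the additional assumption the polynomials $f_m/\rho$ vanish at $\ka=1$.
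\end{proof}

\begin{theorem}\label{omega}
The Bethe vector extends to a regular map $\omega:\X\to\F_{N,M}$, and $H_\ga\omega=E\omega$. For $p,p'\in\X_\ga$ we have
\begin{equation}\label{gram}
\bigl(\omega(p^*),\omega(p')\bigr)=
\begin{cases}\pm P(0)^{N-L}\operatorname{Res}(Q,R)\,J(p),&p'=p,\\ 0,&p'\ne p.\end{cases}
\end{equation}
The sign depends only on $L,N,M$.
\end{theorem}

\begin{proof}
Let $t_a=v_j+h$ and $t_b=v_j-h$. In a non-zero term of \eqref{xi} the variable $t_a$ must occupy a place $m\ge j$, and $t_b$ a place $m\le j$. Then $t_b$ precedes $t_a$, and the term contains the factor $t_b-t_a+2h=0$. So $\xi=0$, and Lemma \ref{divide} applies to the components of $\psi$.

Over $\Gamma_0$ the eigenvalue equation holds by Section 2.3, and \eqref{gram} follows from Theorem \ref{norm thm} and Lemma \ref{jac}. By Lemma \ref{dense} they hold everywhere.
\end{proof}

\subsection{The highest weight property}
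For regular solutions of the periodic chain the highest weight property is proved in \cite{EKS1}. We need a version that covers singular and degenerate solutions.

\begin{lemma}\label{hw}
The components of $e\,\omega$ are divisible by $\ka-1$, and those of $\eta\,\omega$ by $\tilde\ka-1$, in the ring of regular functions on $\X$.
\end{lemma}

\begin{proof}
The first statement follows from Theorem \ref{XXX} and Lemma \ref{divide}. For the second, let $\bz$ be generic and $\bt$ arbitrary. For $x\in\Z$ and $\bx'\in\Z^{N-2}$ set
\[
\theta(x,\bx')=(-1)^x\,\psi_{12}(x,x,\bx'),
\]
where the subscripts fix the first two spin indices. Then $(\eta\psi)(\bx')=\sum_{x=1}^L\theta(x,\bx')$.

The coordinates of $\bx'$ cut the line into closed intervals. On each of them $\theta$ is a combination of the progressions $(-z_iz_j)^x$. We sum the infinite tails by the rule
\[
\sum_{x\le m}y^x=-\sum_{x>m}y^x=\frac{y^{m+1}}{y-1}.
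\]
This summation over $\Z$ is linear and invariant under shifts. Put $\chi(\bx')=\sum_{x\in\Z}\theta(x,\bx')$.

We claim that $\chi=0$. The function $\psi$ vanishes when three coordinates coincide. So its eigenvalue equation gives
\[
(H'+U-E)\,\theta(x,\cdot)=(-1)^x\bigl(q(x)+q(x-1)\bigr),
\]
where $q(x)=\psi_{12}(x+1,x,\cdot)+\psi_{12}(x,x+1,\cdot)$ and $H'$ is the hamiltonian on $\Z^{N-2}$. The right side telescopes, so $H'\chi=(E-U)\chi$.

Now sum the progressions interval by interval. For $N=2$ this gives $\chi=0$ at once. For $N>2$ it expresses $\chi$, on the closed chamber $x'_1\le\dots\le x'_{N-2}$, as a combination of plane waves. The multipliers of each wave are obtained from $\bz$ by replacing three entries $z_i,z_j,z_m$ with the single entry $-z_iz_jz_m$. For generic $\bz$ none of these waves has free eigenvalue $E-U$. The equation $H'\chi=(E-U)\chi$ far from the walls therefore forces all their coefficients to vanish. This proves the claim, and by continuity $\chi=0$ whenever $z_iz_j\ne-1$ for all $i\ne j$.

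For $\bx'\in\{1,\dots,L\}^{N-2}$ put $\phi(\bx')=\sum_{x\le0}\theta(x,\bx')$. At a solution over $\Gamma_0$, applying \eqref{cyc} twice gives $\sum_{x>L}\theta=-(-1)^Lg_1g_2\,\phi$. Thus $\chi=0$ says that
\[
\eta\psi=(\tilde\ka^{-1}-1)\,\phi .
\]

It remains to check that Lemma \ref{divide} applies to $\phi$. In $\phi$ the terms of \eqref{psi} for $\sigma$ and $\sigma\cdot(1,2)$ have the same denominator $1+z_{\sigma(1)}z_{\sigma(2)}$. They combine into a multiple of $\xi(\bv_\sigma,\bt)-\xi(\bv_{\sigma\cdot(1,2)},\bt)$. This difference is divisible by $v_{\sigma(1)}-v_{\sigma(2)}$, and hence by the denominator. So $\phi$ is a Laurent polynomial. It inherits the symmetry and vanishing properties of $\psi$, and thus $\phi/(\Delta(\bz)\rho)$ is regular on $\X$. Lemma \ref{dense} finishes the proof.
\end{proof}

\section{Completeness of the Bethe Ansatz}

Let $\OO(\X_\ga)$ be the algebra of functions on the finite scheme $\X_\ga$. The restriction of $\omega$ to $\X_\ga$ is an element of $\F_{N,M}\otimes\OO(\X_\ga)$. It defines a linear map
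\[
\omega_\ga:\OO(\X_\ga)^*\to\F_{N,M}.
\]
Evaluation at a solution $p$ is sent to $\omega(p)$. At a degenerate solution the other functionals supported at $p$ give derivatives of the Bethe vector.

\begin{theorem}\label{complex thm}
For every $\ga\in\Gamma$ the map $\omega_\ga$ is an isomorphism onto $\Sing_\ga\F_{N,M}$. It identifies $H_\ga$ with the transpose of multiplication by $E$. In particular, the Bethe vectors of all solutions are non-zero and linearly independent.
\end{theorem}

\begin{proof}
Let $f$ be a polynomial function on $\C^{2N}$. For generic $\ga'$ close to $\ga$ put
\[
u_f(\ga')=\sum_p\frac{f(p)\ \omega(p^*)}{(\omega(p^*),\omega(p))},
\]
where $p$ runs over the points of $\X_{\ga'}$ close to $\X_\ga$. By \eqref{gram} the denominator is the Jacobian $J$ times a nowhere vanishing regular function. So $u_f(\ga')$ is a sum of Grothendieck residues. It equals an integral over a cycle independent of $\ga'$, and hence extends holomorphically to a neighborhood of $\ga$, see \cite[Section 5.1]{GH}.

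By \eqref{gram} we have $(u_f(\ga'),\omega(p))=f(p)$ for generic $\ga'$. Since $\X$ is reduced, $(u_f,\omega)=f$ as holomorphic functions on a neighborhood of $\X_\ga$ in $\X$. Restricting to the fiber, we see that the map
\[
\F_{N,M}\to\OO(\X_\ga),\qquad u\mapsto(u,\omega),
\]
is surjective. Therefore its transpose $\omega_\ga$ is injective.

The image of $\omega_\ga$ lies in $\Sing_\ga\F_{N,M}$ by Lemma \ref{hw}, and the dimensions agree by Theorem \ref{count}. The statement on $H_\ga$ follows from the equation $H_\ga\omega=E\omega$ on $\X$.
\end{proof}

\begin{theorem}\label{real thm}
Let $U\neq0$ be real and $|g_1|=|g_2|=1$. Then:
\begin{enumerate}
\item[(i)] Every solution of \eqref{poly} is non-degenerate, and the number of solutions is given by \eqref{dim}.
\item[(ii)] Every solution is self-conjugate: the roots of $P$ are permuted by $z\mapsto1/\bar z$, and the roots of $Q$ by $t\mapsto-\bar t$.
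\item[(iii)] The Bethe vectors form an orthogonal basis of $\Sing_\ga\F_{N,M}$, and
\[
\|\omega(p)\|^2=|\operatorname{Res}(Q,R)\,J(p)| .
\]
\item[(iv)] At a regular solution $\|\psi(\bz,\bt)\|^2=(-1)^m\,\mathcal N\,G$, where $2m$ is the number of $z_j$ off the unit circle.
\end{enumerate}
\end{theorem}

\begin{proof}
For real $\ga$ we have $\overline{\ga^*}=\ga$. Hence for $p\in\X_\ga$ the complex conjugate $p^\dagger$ of $p^*$ again lies in $\X_\ga$, and $\omega(p^*)=\overline{\omega(p^\dagger)}$. By Theorem \ref{complex thm},
\[
\bigl(\omega(p^*),\omega(p^\dagger)\bigr)=\|\omega(p^\dagger)\|^2\ne0 .
\]
Formula \eqref{gram} now forces $p^\dagger=p$ and $J(p)\ne0$. Together with Theorem \ref{count}, this proves (i) and (ii).

Since $\omega(p^*)=\overline{\omega(p)}$ and $|P(0)|=1$, part (iii) follows from \eqref{gram} and Theorem \ref{complex thm}. By (ii), $\bar{\bz}$ differs from $\bz^{-1}$ by $m$ transpositions, and $\bar{\bt}$ is a reordering of $-\bt$. So (iv) follows from Theorem \ref{norm thm}.
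\end{proof}

For $g_1=g_2=1$, part (iv) is the formula conjectured in \cite{GK}, up to the normalization of the wave function.

\begin{corollary}
Consider the periodic chain of even length with real $U\ne0$. Let $p$ run over the solutions for all $0\le2M\le N\le L$. Then the vectors
\[
(e^\dagger)^i(\eta^\dagger)^j\,\omega(p),\qquad 0\le i\le N-2M,\quad 0\le j\le L-N,
\]
form an orthogonal basis of $\F$. They are eigenvectors of $H$ with eigenvalues $E(\bz)+jU$.
\end{corollary}

This follows from Theorem \ref{real thm} by decomposing $\F$ under $sl_2\oplus sl_2$.

\begin{corollary}
Fix twists with $|g_1|=|g_2|=1$. On each of the half-lines $U>0$ and $U<0$, the solutions $(P,Q)$ and their Bethe vectors form real-analytic families, and no two families of solutions meet.
\end{corollary}

Indeed, all solutions are non-degenerate and their number does not depend on $U$, so the implicit function theorem applies along the whole half-line.

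\end{document}
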